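\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\DeclareMathOperator{\betti}{b_1}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\free}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\MN}[1]{\Q(\!(#1)\!)}
\newcommand{\onto}{\twoheadrightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Counting cocycles]{Krull dimension for limit groups:\\ counting cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{limit group, Krull dimension, Malcev--Neumann series}
\subjclass[2020]{Primary: 20F65; Secondary: 20E05, 20E06}

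\begin{document}

\begin{abstract}
We give a short proof of Louder's theorem that a chain of proper epimorphisms of $N$--generated limit groups has length bounded in terms of $N$. Starting from the embedding of limit groups in iterated extensions of centralizers, the proof uses only Bass--Serre theory and linear algebra over a division ring. It gives an explicit bound.
\end{abstract}

\maketitle

\section{Introduction}

A descending chain of irreducible varieties in affine $N$--space over a field has at most $N$ steps, because dimension drops at each one. Systems of equations over a nonabelian free group $\free$ also define varieties. The irreducible ones in $\free^N$ are the sets $\Hom(L,\free)$ with $L$ an $N$--generated limit group, and inclusions between them correspond to epimorphisms of limit groups. Sela asked whether the lengths of chains are again bounded in terms of $N$, and Louder showed that they are.

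\begin{definition}[Limit group]
A finitely generated group $L$ is a \emph{limit group} if each finite subset of $L$ is mapped injectively by some homomorphism $L\to\free$.
\end{definition}

This agrees with the definition by stable kernels~\cite[Theorem~4.6]{Sela}. We write $\rk$ for the least number of generators of a group and $\betti$ for its first Betti number.

\begin{theorem}[Krull dimension for limit groups \cite{LouderII,Louder}]
\label{thr:krull}
There is a function $D(N)$ with the following property. If
\[
L_0\onto L_1\onto\dotsb\onto L_k
\]
are epimorphisms of limit groups and $\rk(L_0)\leq N$, then at most $D(N)$ of them fail to be isomorphisms.
\end{theorem}

The only earlier proof we know of is Louder's. It appeared in four parts, and the published account is~\cite{Louder}. It bounds the length of strict resolutions using $SL(2,\mathbb{C})$ representation varieties~\cite{LouderI}, aligns the JSJ decompositions of the groups in a long chain~\cite{LouderII}, and then controls the roots which are adjoined to their vertex groups~\cite{LouderIII,LouderIV}. The proof below uses none of these steps and no JSJ theory. It gives $D(N)\leq 2^{2^{O(N\log N)}}$. Remark~\ref{rem:lower} shows that $D(N)$ must be at least exponential.

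The argument runs as follows. Split the first group of a long chain over cyclic subgroups, so that the vertex groups are simpler (Section~\ref{sec:complexity}). By induction, the images of the vertex groups do not change along some long stretch of the chain. Gluing these images together gives a group $P$ which maps onto every group $G$ of a slightly shorter stretch. The map $P\onto G$ is \emph{regular}: its kernel is free, and the abelianized kernel is detected by cocycles with values in a division ring containing $\Q G$ (Sections~\ref{sec:independence} and~\ref{sec:regular}). Repeating this inside the stretch produces a long chain of groups, all regular over one $G$. The dimension of the space of cocycles drops at every step of such a chain, which is a contradiction (Section~\ref{sec:lifting}). The groups $P$ are not required to be limit groups, and the splittings chosen at different stages are never compared. This is why neither alignment nor adjunction of roots is needed.

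Several ideas are borrowed. Inducting on subgroups of a fixed sequence, and inserting auxiliary groups between its terms, is Louder's plan. Controlling a cyclic hierarchy by first homology goes back to Sela~\cite[\S4]{Sela}. Playing a free kernel against a dimension count over a division ring, as in Lemma~\ref{lem:count}, is Jaikin-Zapirain's method for embedding groups in free pro-$p$ groups~\cite{Jaikin}; see also~\cite{JM}. He proves, for subgroups of free pro-$p$ groups, that the augmentation ideal modulo that of a maximal abelian subgroup embeds in a vector space over the division ring. Lemma~\ref{lem:independence} is a counterpart for limit groups, which we prove directly. Finally, Definition~\ref{def:cylinder} is a variant of the cylinders of Guirardel and Levitt~\cite{GL}.

\section{Preliminaries}

We quote two theorems about limit groups.

\begin{theorem}[Basic properties {\cite[Proposition~3.1]{CG}}]
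Let $L$ be a limit group.
\begin{itemize}
\item $L$ is torsion-free, commutation is transitive on $L\setminus\{1\}$, and maximal abelian subgroups are malnormal.
\item Finitely generated subgroups of $L$ are limit groups.
\item $\betti(L)\geq1$ if $L$ is nontrivial, and $\betti(L)\geq2$ if $L$ is not cyclic.
\item $L$ has a total order invariant under left and right multiplication.
\end{itemize}
\end{theorem}

An \emph{extension of centralizers} of $\Gamma$ is a group $\Gamma'=\Gamma*_CE$, where $C$ is a maximal abelian subgroup of $\Gamma$ and $E=C\times\Z^s$ with $s\geq1$. We call the vertices $g\Gamma$ and $gE$ of its Bass--Serre tree \emph{$\Gamma$--vertices} and \emph{$E$--vertices}.

\begin{theorem}[Kharlampovich--Myasnikov {\cite[Theorem~4]{KM}}; see {\cite[Theorem~4.2]{CG}}]
\label{thr:KM}
A finitely generated group is a limit group if and only if it embeds in a group obtained from a free group of finite rank by finitely many extensions of centralizers.
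\end{theorem}

The next two lemmas are standard.

\begin{lemma}[Abelian subgroups]
\label{lem:abelian}
Let $\Gamma$ be an iterated extension of centralizers of a free group, and let $\Gamma'=\Gamma*_CE$ be a further one. The maximal abelian subgroups of $\Gamma'$ are of three types:
\begin{enumerate}
\item[(a)] cyclic groups generated by hyperbolic elements, no two of which fix a common end of the Bass--Serre tree;
\item[(b)] the conjugates of $E$;
\item[(c)] the conjugates of the maximal abelian subgroups of $\Gamma$ which are not conjugate to $C$ in $\Gamma$.
\end{enumerate}
A subgroup of type (b) or (c) fixes exactly one vertex.
\end{lemma}

\begin{proof}
An element of $E\setminus C$ fixes only the vertex $E$. A nontrivial element of a subgroup of $\Gamma$ as in (c) fixes only the vertex $\Gamma$. The centralizers of these elements fix the same vertices, so the subgroups in (b) and (c) are maximal abelian. They contain all elliptic elements. Any other maximal abelian subgroup therefore acts freely on an axis, and is cyclic. Since $C$ is malnormal in $\Gamma$, no nontrivial element fixes a segment of length three. The commutator of two hyperbolic elements with a common fixed end fixes a ray, so it is trivial.
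\end{proof}

\begin{definition}[Tower]
In this paper a \emph{tower} is a group $\Gamma=\Gamma_n$, where $\Gamma_0$ is nonabelian free of finite rank and each
\[
\Gamma_k=\Gamma_{k-1}*_{C_k}E_k,\qquad E_k=C_k\times\Z^{s_k},
\]
is an extension of centralizers with $C_k$ \emph{cyclic}. Since $\Gamma$ retracts onto $\Gamma_k$, there is a homomorphism $\tau_k\colon\Gamma\to\Z^{s_k}$ which kills $\Gamma_{k-1}$ and restricts to the projection on $E_k$.
\end{definition}

\begin{lemma}
\label{lem:tower}
Every limit group $L$ embeds in a tower. The abelian subgroups of $L$ are free abelian of rank at most $\betti(L)+1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:abelian} and induction, a noncyclic maximal abelian subgroup of a tower is conjugate to some $E_k$. Extending this centralizer has the same effect as increasing $s_k$, and the later $C_l$ remain maximal abelian by the same lemma. So every extension of centralizers of a tower is a tower, and Theorem~\ref{thr:KM} gives the first claim. A noncyclic abelian subgroup of $L$ is conjugate into some $E_k$, where $\tau_k$ has cyclic kernel, and $\tau_k(L)$ has rank at most $\betti(L)$. This gives the second claim.
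\end{proof}

Let $\Gamma$ be a group with a bi-invariant total order. The formal sums $\sum_g a_gg$ with $a_g\in\Q$ and well-ordered support form a division ring $\MN{\Gamma}$, by a theorem of Malcev and Neumann~\cite{Malcev,Neumann}. Subgroups of $\Gamma$ carry the induced order. A \emph{cocycle} on a group $H$ with values in a left $H$--module is a map $\delta$ satisfying $\delta(gh)=\delta(g)+g\delta(h)$.

\section{Decreasing the complexity}
\label{sec:complexity}

\begin{definition}[Complexity]
Let $H$ be a finitely generated subgroup of a limit group $L$. Let $r(H,L)$ be the dimension of the image of $H_1(H;\Q)$ in $H_1(L;\Q)$. The \emph{complexity} of $H$ in $L$ is
\[
c(H,L)=\betti(H)+r(H,L).
\]
\end{definition}

Only the trivial subgroup has complexity zero. If $\varphi\colon L\to L'$ is a homomorphism of limit groups, then $c(\varphi(H),L')\leq c(H,L)$. We will prove the following by induction on $c$.

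\begin{theorem}[Krull dimension for subgroups]
\label{thr:subgroups}
There is a function $B(c)$ with the following property. Let $L_0\to L_1\to\dotsb\to L_k$ be homomorphisms of limit groups, let $H_0\leq L_0$ be finitely generated with $c(H_0,L_0)\leq c$, and let $H_j$ be its image in $L_j$. Then at most $B(c)$ of the maps $H_j\onto H_{j+1}$ have nontrivial kernel.
\end{theorem}

Theorem~\ref{thr:krull} is the case $H_0=L_0$, with $D(N)=B(2N)$. The induction is made possible by the next lemma.

\begin{lemma}[Splitting]
\label{lem:split}
Let $H$ be a finitely generated nonabelian subgroup of a limit group $L$, and put $b=\betti(H)$. Then $H$ is the fundamental group of a graph of groups $\Delta$, with trivial or infinite cyclic edge groups and nontrivial finitely generated vertex groups $H_v$, such that
\begin{enumerate}
\item $\sum_v(\betti(H_v)-1)\leq b-1$;
\item $\Delta$ has at most $4(b-1)$ edges;
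\item $c(H_v,L)<c(H,L)$ for every $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $H$ is a free product of two nontrivial groups, use that splitting. Otherwise, embed $L$ in a tower and let $k$ be least such that $H$ is conjugate into $\Gamma_k$. We may assume $H\leq\Gamma_k$, and $k\geq1$ because $H$ is not free. Then $H$ fixes no vertex of the Bass--Serre tree of $\Gamma_{k-1}*_{C_k}E_k$. Let $T$ be its minimal subtree, and let $\Delta$ be the finite quotient graph of groups, with $n$ vertices and $e$ edges. The edge groups are infinite cyclic since $H$ is freely indecomposable, and so the vertex groups are finitely generated.

By minimality, every vertex of $T$ meets at least two edges of $T$. At a $\Gamma$--vertex the stabilizers of two such edges do not commute, by malnormality of $C_k$. Hence the $\Gamma$--vertices of $\Delta$ carry nonabelian groups.

The Mayer--Vietoris sequence gives
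\[
b\geq\sum_v\betti(H_v)-e+\betti(\Delta),\qquad \betti(\Delta)=e-n+1.
\]
This is (1). The summands in (1) are nonnegative, and are positive when $H_v$ is not cyclic. So at most $b-1$ vertex groups are noncyclic.

Suppose $H_w$ is cyclic. Then $w$ is an $E$--vertex. Since $H_w$ contains an edge group and $E_k/C_k$ is torsion-free, $H_w$ fixes every edge at the corresponding vertex of $T$. Thus $w$ has valence at least two in $\Delta$. No two $E$--vertices are adjacent, so there are at most $e/2$ such $w$. Therefore $b\geq\betti(\Delta)\geq e/2-(b-1)+1$, which is (2).

For (3), note that $r(H_v,L)\leq r(H,L)$ for all $v$. If $v$ is a $\Gamma$--vertex of $\Delta$, then (1) gives $\betti(H_v)\leq b$, and $\betti(H_w)<b$ for all $w\neq v$. It remains to treat $v$ when it is the only $\Gamma$--vertex of $\Delta$. The rule $g\Gamma_{k-1}\mapsto\tau_k(g)$ takes distinct values at distinct neighbors of an $E$--vertex. Two such neighbors lie in $T$, and they are in the same $H$--orbit, so $\tau_k(H)\neq0$. On the other hand $\tau_k(H_v)=0$. As $\tau_k$ is defined on all of $L$, it follows that $r(H_v,L)<r(H,L)$.
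\end{proof}

\begin{corollary}
\label{cor:rank}
A finitely generated subgroup $H$ of a limit group $L$ satisfies $\rk(H)\leq4c(H,L)^2$.
\end{corollary}

\begin{proof}
Put $c=c(H,L)$ and $b=\betti(H)\leq c$. It suffices to show that $\rk(H)-1\leq4c(b-1)$ for $H\neq1$. This is clear if $H$ is abelian. Otherwise $H$ is generated by the $n$ vertex groups of $\Delta$ and $e-n+1$ stable letters. By induction on $c$,
\[
\rk(H)-1\leq\sum_v(\rk(H_v)-1)+e\leq4(c-1)(b-1)+4(b-1).\qedhere
\]
\end{proof}

\section{Separating abelian subgroups}
\label{sec:independence}

Let $\Gamma$ be a tower with a bi-invariant order. A cocycle $\delta\colon\Gamma\to\MN{\Gamma}^m$ defines an affine action $g\cdot p=gp+\delta(g)$. Each $g\neq1$ has exactly one fixed point, $p_g=(1-g)^{-1}\delta(g)$. Hence each maximal abelian subgroup $Z$ has exactly one fixed point $p_Z$, and $g\cdot p_Z=p_{gZg^{-1}}$. If $g>1$ then
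\begin{equation}
\label{eq:limit}
p_g=\lim_{n\to\infty}\delta(g^n),
\end{equation}
in the sense that each coefficient is eventually constant. Indeed $\delta(g^n)=p_g-g^np_g$, and for any $x\in\Gamma$ the decreasing sequence $g^{-n}x$ meets the well-ordered support of $p_g$ only finitely often.

\begin{lemma}[Independence of fixed points]
\label{lem:independence}
There is a cocycle $\delta\colon\Gamma\to\MN{\Gamma}^m$, for some $m$, whose points $p_Z$ are affinely independent over $\Q$. That is, if $\lambda$ is a finitely supported rational function on the set of maximal abelian subgroups, and
\begin{equation}
\label{eq:relation}
\sum_Z\lambda_Z=0,\qquad\sum_Z\lambda_Zp_Z=0,
\end{equation}
then $\lambda=0$.
\end{lemma}

\begin{proof}
We induct on the height of the tower. If $\Gamma$ is free of rank $m$, identify $(\Q\Gamma)^m$ with the $1$--chains of its Cayley tree, and let $\delta(g)$ be the path from $1$ to $g$. By~\eqref{eq:limit}, $p_Z$ is the ray from $1$ to an end of the axis of $Z$. Distinct $Z$ give distinct ends, and rays to distinct ends are linearly independent.

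Now let $\Gamma'=\Gamma*_CE$ be ordered, and let $\delta$ be a cocycle as in the lemma for $\Gamma$ with the induced order. After moving the origin to $p_C$ we have $\delta(C)=0$. Extend $\delta$ to a cocycle $\Gamma'\to\MN{\Gamma'}^m$ by setting $\delta(E)=0$.

Let $u$ and $w$ be the vertices $\Gamma$ and $E$ of the Bass--Serre tree. If $x$ is an end, or a vertex other than $u$, let $e(x)$ be the first edge on the way from $u$ to $x$. For an edge $e=\gamma C$ at $u$ put
\[
q_e=\delta(\gamma)=\gamma\cdot p_C=p_{\gamma C\gamma^{-1}}.
\]
Write $p|_\Gamma$ for the part of $p\in\MN{\Gamma'}^m$ supported on $\Gamma$. For $g\in\Gamma'$, take a normal form $gE=\gamma_1z_1\gamma_2\dotsm z_{n-1}\gamma_nE$, where $\gamma_1\in\Gamma$, the later $\gamma_i$ are in $\Gamma\setminus C$, and $z_i\in E\setminus C$. Then
\[
\delta(g)=\delta(\gamma_1)+\gamma_1z_1\delta(\gamma_2)+\gamma_1z_1\gamma_2z_2\delta(\gamma_3)+\dotsb.
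\]
Every term but the first is supported on a left coset of $\Gamma$ other than $\Gamma$. So
\begin{equation}
\label{eq:first}
\delta(g)|_\Gamma=q_{e(gw)}.
\end{equation}

Let $Z$ be a maximal abelian subgroup of $\Gamma'$. If it has type (a) in Lemma~\ref{lem:abelian}, let $x(Z)$ be the attracting end of its generator $g>1$. Otherwise let $x(Z)$ be its fixed vertex. We claim that
\begin{equation}
\label{eq:direction}
p_Z|_\Gamma=q_{e(x(Z))}\qquad\text{whenever }x(Z)\neq u.
\end{equation}
In type (a) this follows from~\eqref{eq:limit} and~\eqref{eq:first}. In type (b) we have $Z=gEg^{-1}$, $x(Z)=gw$ and $p_Z=\delta(g)$, so it is~\eqref{eq:first}. In type (c) we have $Z=gYg^{-1}$ with $Y\leq\Gamma$ and $g\notin\Gamma$, and $p_Z=\delta(g)+gp_Y$. The second term is supported on $g\Gamma$, and $e(gw)=e(gu)$, so~\eqref{eq:first} applies again.

Suppose $\lambda$ satisfies~\eqref{eq:relation}, and regard $\lambda_Z$ as a weight placed at $x(Z)$. For an edge $e$ at $u$, let $\lambda(e)$ be the total weight lying beyond $e$. Restricting~\eqref{eq:relation} to $\Gamma$ and using~\eqref{eq:direction} gives
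\[
\sum_{x(Z)=u}\lambda_Zp_Z+\sum_e\lambda(e)q_e=0.
\]
This is an affine relation among the fixed points of distinct maximal abelian subgroups of $\Gamma$, so all its coefficients vanish. The affine action of $\Gamma'$ permutes the solutions of~\eqref{eq:relation}, so the same conclusion holds at every $\Gamma$--vertex. Thus $\lambda$ vanishes on subgroups of type (c). Moreover, since every edge meets a $\Gamma$--vertex and the total weight is zero, the weight on either side of any edge is zero.

The map $x$ is injective on subgroups of types (a) and (b). An end is separated by a single edge from the finitely many other points carrying weight, so it has weight zero. The weight of an $E$--vertex is minus the sum of the weights beyond its incident edges, so it too is zero.
\end{proof}

\section{Constructing regular homomorphisms}
\label{sec:regular}

For each limit group $G$, fix once and for all an ordered tower $\Gamma_G\geq G$. This determines $\MN{G}$. Given $P\onto G$, the cocycles $P\to\MN{G}$ form a right vector space $\Der(P)$ over $\MN{G}$. A cocycle is determined by its values on generators, so $\dim\Der(P)\leq\rk(P)$.

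\begin{definition}[Regular]
An epimorphism from a group $P$ onto a limit group $G$ is \emph{regular} if its kernel $K$ is free and, for each $x\in K\setminus[K,K]$, some $\delta\in\Der(P)$ has $\delta(x)\neq0$.
\end{definition}

\begin{lemma}[Regular chains are short]
\label{lem:count}
Let $P_1\onto\dotsb\onto P_n\onto G$ be epimorphisms. Suppose that every $P_i\onto G$ is regular and that no $P_i\onto P_{i+1}$ is injective. Then $n\leq\rk(P_1)+1$.
\end{lemma}

\begin{proof}
Pulling back embeds $\Der(P_{i+1})$ in $\Der(P_i)$, and it suffices to show that this embedding is proper. Let $K$ and $K'$ be the kernels of the maps from $P_i$ and $P_{i+1}$ to $G$. The kernel $J\neq1$ of $P_i\onto P_{i+1}$ is also the kernel of $K\onto K'$. The latter map has a section, since $K'$ is free.

If $J\leq[K,K]$, the section is onto modulo $[K,K]$, and hence onto modulo every term of the lower central series of $K$. Then $J$ lies in every term of that series. This is impossible, since free groups are residually nilpotent~\cite{Magnus}. So there is $x\in J\setminus[K,K]$, and a cocycle which does not vanish at $x$ is not pulled back from $P_{i+1}$.
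\end{proof}

For the rest of this section, $H$ is a group acting without inversions on a tree $T$ which is not a point, with cyclic or trivial edge stabilizers, and $\varphi\colon H\onto G$ is an epimorphism onto a limit group, with kernel $R$. Stabilizers are denoted by subscripts.

\begin{definition}[Cylinders]
\label{def:cylinder}
An edge $e$ of $T$ is \emph{dead} if $\varphi(H_e)=1$, and \emph{live} otherwise. If $e$ is live, $Z(e)$ is the maximal abelian subgroup of $\Gamma_G$ containing $\varphi(H_e)$. A \emph{cylinder} is either a single dead edge, or a maximal subtree consisting of live edges with the same $Z(e)$.
\end{definition}

The cylinders partition the edges of $T$ and are permuted by $H$. We record two properties.
\begin{enumerate}
\item[(C1)] \emph{The subgroups $R\cap H_v$, for $v$ a vertex of $T$, determine the cylinders.} Indeed, an edge $e$ at $v$ is dead exactly when $H_e\leq R\cap H_v$. Two live edges $e,e'$ at $v$ are in the same cylinder exactly when $[H_e,H_{e'}]\leq R\cap H_v$.
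\item[(C2)] \emph{If $Y$ is a cylinder then $\varphi(H_Y)$ is abelian.} It is trivial if $Y$ is a dead edge. Otherwise it normalizes $Z(e)$ for $e$ in $Y$, and so lies in $Z(e)$.
\end{enumerate}

\begin{theorem}[Regular factorization]
\label{thr:regular}
Let $R^\circ$ be the normal subgroup of $H$ generated by the groups $R\cap H_v$ and $R\cap H_Y$, over all vertices $v$ and cylinders $Y$ of $T$. Then $H/R^\circ\onto G$ is regular.
\end{theorem}

\begin{proof}
Form a bipartite graph $S$ with a black vertex for each vertex of $T$, a white vertex for each cylinder, and an edge for each incidence. It is obtained from $T$ by replacing every cylinder by the cone on its vertex set, so it is a tree. Let $X=R\backslash S$, a graph on which $G$ acts. The group $R^\circ$ is generated by the vertex stabilizers of the action of $R$ on $S$. By~\cite[\S I.5.4]{Serre}, the kernel $K=R/R^\circ$ is isomorphic to $\pi_1(X)$, and is therefore free.

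Orient the edges from black to white. For a black vertex $v$ of $X$, let $\Lambda_v$ be the space of finite rational combinations of edges at $v$ with coefficient sum zero. Put $\Lambda=\bigoplus_v\Lambda_v\leq C_1(X;\Q)$. Fix a white vertex $y$ of $S$, and send $h\in H$ to the image in $C_1(X;\Q)$ of the path from $y$ to $hy$. This is a cocycle with values in $\Lambda$. Its restriction to $R$ is the composition
\[
R\onto\pi_1(X)\onto H_1(X;\Z)\leq\Lambda.
\]
So it descends to $H/R^\circ$, and it is nonzero on $K\setminus[K,K]$. It remains to find, for each nonzero $\xi\in\Lambda$, a $\Q G$--linear map $F\colon\Lambda\to\MN{G}$ with $F(\xi)\neq0$.

Choose $v$ such that the component $\xi_v\in\Lambda_v$ is nonzero, and let $A\leq G$ be the stabilizer of $v$. It is enough to find a $\Q A$--linear map
\[
f\colon\Lambda_v\to\MN{A}\qquad\text{with }f(\xi_v)\neq0.
\]
Indeed, put $F(g\lambda)=gf(\lambda)$ for $g\in G$ and $\lambda\in\Lambda_v$, and let $F$ vanish on the summands outside the orbit of $v$. Then $F(\Lambda_{gv})$ is supported on $gA$, so the part of $F(\xi)$ supported on $A$ is $f(\xi_v)$.

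Each edge $\varepsilon$ at $v$ comes from a cylinder through a fixed lift of $v$, and is dead or live according to that cylinder. The group $A$ acts freely on the dead edges. A live edge inherits from its cylinder a maximal abelian subgroup $Z(\varepsilon)$ of $\Gamma_G$, and $Z(a\varepsilon)=aZ(\varepsilon)a^{-1}$ for $a\in A$. Distinct live edges at $v$ have distinct subgroups, by the maximality of cylinders.

If some dead edge $\varepsilon$ has nonzero coefficient in $\xi_v$, take $f(\lambda)=\sum_{a\in A}\lambda_{a\varepsilon}\,a$.

Otherwise, apply Lemma~\ref{lem:independence} to $\Gamma_G$. For live $\varepsilon$ set $p_\varepsilon=p_{Z(\varepsilon)}$. In each $A$--orbit of dead edges choose one edge $\varepsilon$ and set $p_{a\varepsilon}=a\cdot0$. Then $p_{a\varepsilon}=a\cdot p_\varepsilon$ for all $a\in A$ and all edges $\varepsilon$ at $v$. Since coefficients sum to zero, the map
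\[
f_0\colon\Lambda_v\to\MN{\Gamma_G}^m,\qquad f_0(\lambda)=\sum_\varepsilon\lambda_\varepsilon p_\varepsilon,
\]
is $\Q A$--linear, and $f_0(\xi_v)\neq0$ by the lemma. Choose a coordinate and a right coset $A\gamma$ on which $f_0(\xi_v)$ is nonzero. Taking that coordinate of $f_0$, keeping the part supported on $A\gamma$, and multiplying on the right by $\gamma^{-1}$ gives the required $f$.
\end{proof}

\section{Lifting dimension bounds}
\label{sec:lifting}

We now prove Theorem~\ref{thr:subgroups}. Take $B(0)=0$. Let $c\geq1$, assume the theorem for $c-1$, and define
\begin{equation}
\label{eq:recursion}
M=\bigl(4cB(c-1)+1\bigr)\bigl(4c(c+1)+1\bigr),\qquad B(c)=(2M)^{4c^2+2}.
\end{equation}
Let $L_j$ and $H_j$ be as in the theorem. Then $c(H_j,L_j)\leq c$ for all $j$. After deleting terms and composing maps, we may assume that none of the maps $H_j\onto H_{j+1}$ is injective. We must bound $k$. An interval of indices $[j,j+\ell]$ has \emph{length} $\ell$.

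\begin{lemma}[Inserting a regular quotient]
\label{lem:insert}
Suppose $\ell\geq1$ and $i+M\ell\leq k$. Then there are an interval $[j,j+\ell]\subseteq[i,i+M\ell]$ and a factorization $H_i\onto P\onto H_j$ of the given map such that $P\onto H_l$ is regular for every $l\in[j,j+\ell]$.
\end{lemma}

\begin{proof}
Put $H=H_i$ and $R_l=\ker(H\onto H_l)$. The group $H$ is nonabelian, since otherwise its rank, which is at most $c$, would drop at each of the next $M\ell>c$ steps. Let $T$ be the Bass--Serre tree of the splitting of $H\leq L_i$ given by Lemma~\ref{lem:split}. It has at most $4c$ orbits of vertices and at most $4c$ orbits of edges.

Each vertex group has complexity at most $c-1$ in $L_i$. By the inductive hypothesis, the increasing sequence $(R_l\cap H_v)_l$ changes at most $B(c-1)$ times for each orbit of vertices $v$. Cut $[i,i+M\ell]$ into $4cB(c-1)+1$ consecutive intervals of equal length. On one of them, $I$, all the groups $R_l\cap H_v$ are constant. By (C1), the maps $H\onto H_l$ with $l\in I$ all define the same cylinders.

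There are at most $4c$ orbits of cylinders $Y$. For $l\in I$, the image of $H_Y$ in $H_l$ is free abelian of rank at most $c+1$, by (C2) and Lemma~\ref{lem:tower}. This rank drops whenever $R_l\cap H_Y$ changes, so there are at most $4c(c+1)$ changes in all. Since $I$ has length $(4c(c+1)+1)\ell$, it contains an interval $[j,j+\ell]$ on which all the groups $R_l\cap H_Y$ are constant too.

The subgroup $R_l^\circ$ of Theorem~\ref{thr:regular} is therefore the same for all $l\in[j,j+\ell]$. Take $P=H/R_j^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thr:subgroups}]
Put $n=4c^2+2$ and suppose that $k\geq(2M)^n$. Apply Lemma~\ref{lem:insert} with $i=0$ and $\ell=2(2M)^{n-1}$, obtaining a group $P_1$ and an interval $[j,j+\ell]$. The interval $[j+1,j+\ell]$ has length at least $(2M)^{n-1}$. So we can apply the lemma inside it, with $i=j+1$ and $2(2M)^{n-2}$ in place of $\ell$, to obtain $P_2$. The composition
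\[
P_1\onto H_j\onto H_{j+1}\onto P_2
\]
is not injective. Continuing, we obtain $n$ nested intervals and a chain
\[
H_0\onto P_1\onto P_2\onto\dotsb\onto P_n\onto H_l,
\]
where $l$ lies in the last interval, and hence in all of them. Every $P_a\onto H_l$ is regular, and no $P_a\onto P_{a+1}$ is injective. Lemma~\ref{lem:count} and Corollary~\ref{cor:rank} give
\[
n\leq\rk(P_1)+1\leq\rk(H_0)+1\leq4c^2+1,
\]
a contradiction. Hence $k<B(c)$.
\end{proof}

This proves Theorem~\ref{thr:krull}. The recursion~\eqref{eq:recursion} gives $\log\log B(c)=O(c\log c)$, which is the estimate for $D(N)=B(2N)$ stated in the introduction.

\begin{remark}[A lower bound]
\label{rem:lower}
Necessarily $D(N)\geq2^{N-2}$ for $N\geq2$. Let $G\onto G'$ be a proper epimorphism of limit groups with $G$ nonabelian. We claim that its kernel contains an element whose centralizer $C$ in $G$ is cyclic. This is clear if $G$ is free. Otherwise, as in Lemma~\ref{lem:split}, $G$ lies in some $\Gamma_k$ and contains an element $g$ which is hyperbolic in the Bass--Serre tree of $\Gamma_k$. Let $x\neq1$ be in the kernel. If $x$ is elliptic, its fixed set is bounded, so $xg^nxg^{-n}$ is hyperbolic for large $n$. The kernel thus contains a hyperbolic element, and Lemma~\ref{lem:abelian} gives the claim.

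Since $G'$ is torsion-free, $C$ lies in the kernel. Limit groups are closed under free products and extensions of centralizers~\cite{CG}, so
\[
G*\Z\onto G*_C(C\times\Z)\onto G'*\Z
\]
are proper epimorphisms of limit groups. They are nonabelian if $G'\neq1$. Starting from $\free_2\onto\Z^2$, each new generator therefore doubles the length of the chain.
\end{remark}

\end{document}
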